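\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\renewcommand{\paragraph}[1]{\vspace{.2cm}\noindent\textbf{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Insertion Time of Random-Walk Cuckoo Hashing\\ at High Load Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A cuckoo hash table stores each key in one of $d$ random buckets of capacity $b$, and usually inserts a key by a random walk of evictions. Load factor $1-\epsilon$ is feasible with $db=\Theta(\log\epsilon^{-1})$, and experiments have long suggested that the walk then takes $O(\epsilon^{-1})$ expected time. Earlier analyses of the walk either need exponentially larger parameters or leave the dependence on $\epsilon$ unspecified.

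We determine the expected time of random-walk insertion up to a factor of $1+o(1)$ as $db\to\infty$. A single formula covers $d$-ary cuckoo hashing, bucketized cuckoo hashing, and everything in between. It holds at load factor $1-\delta$ for $\delta$ down to within a factor of $1+o(1)$ of the smallest feasible value. In particular:
\begin{itemize}
\item In $d$-ary cuckoo hashing, the expected time is $(1+o(1))\cdot\frac1\delta\cdot\frac{d}{d-\ln\delta^{-1}}$. This is $O(\delta^{-1})$ as soon as $d\ge(1+\Omega(1))\ln\delta^{-1}$.
\item With two choices and buckets of size $b$, the expected number of buckets probed is $O(\delta^{-1})$ whenever $\delta$ is at least $1+\Omega(1)$ times the smallest feasible value.
\end{itemize}
This answers questions of Fotakis, Pagh, Sanders and Spirakis, of Dietzfelbinger and Weidling, and of Kuszmaul and Mitzenmacher.
\end{abstract}

\section{Introduction}

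Cuckoo hashing \cite{PR} is a standard way to build a hash table whose queries look at only a few places in memory. In the general form studied here, the table has $n$ buckets with $b$ slots each, and a key $x$ must live in one of $d$ random buckets $h_1(x),\dots,h_d(x)$. The case $b=1$ is \defn{$d$-ary cuckoo hashing} \cite{FPSS}, and the case $d=2$ is \defn{bucketized cuckoo hashing} \cite{DW}. Either one can reach load factor $1-\epsilon$ with $db=\Theta(\log\epsilon^{-1})$.

The simplest way to insert a key is the \defn{random-walk algorithm}. At any moment one key $x$ is homeless, starting with the new key.
\begin{itemize}
\item The key $x$ picks a uniformly random index $i\in[d]$. If $x$ was just evicted, it excludes the index that it was using. It then \defn{probes} bucket $h_i(x)$.
\item If the bucket has a free slot, $x$ takes it and the insertion ends. Otherwise $x$ replaces a uniformly random one of the $b$ residents, which becomes the homeless key.
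\end{itemize}

This algorithm has been hard to analyze, because it keeps reusing hash values that have already shaped the table. Fotakis, Pagh, Sanders and Spirakis \cite{FPSS} proposed it, and their experiments pointed to an insertion time of $O(\epsilon^{-1})$. Dietzfelbinger and Weidling \cite{DW} asked for an analysis with buckets. Bell and Frieze \cite{BF} proved that the expected time is bounded for $b=1$, fixed $d\ge3$, and any fixed feasible load, but did not quantify the bound. Kuszmaul and Mitzenmacher \cite{KM} achieved $O(\epsilon^{-1})$ with a different algorithm, bubble-up cuckoo hashing. They listed the following among the main problems that remain:
\begin{itemize}
\item \textbf{Question 1:} Does the random walk take $\operatorname{poly}(\epsilon^{-1})$ time when $b=1$ and $d=\Theta(\log\epsilon^{-1})$?
\item \textbf{Question 2:} Does it take $\operatorname{poly}(\epsilon^{-1})$ time when $d=2$ and $b=\Theta(\log\epsilon^{-1})$?
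\end{itemize}

\paragraph{This paper: a formula for the insertion time.}
We answer both questions by computing the expected time, including its leading constant. Put $\Delta=(d-1)b$. For a Poisson variable $X_\lambda$ with mean $\lambda$, define
\[
\psi(\lambda)=\E[(b-X_\lambda)_+],\qquad p(\lambda)=\Pr[X_\lambda<b],\qquad \delta_0=\psi(db)/b .
\]
Even with $bn$ keys, about a $\delta_0$ fraction of the slots cannot be used, because too few keys hash to their buckets. So, up to lower-order fluctuations, no algorithm can exceed load factor $1-\delta_0$. For a load factor $1-\delta$, define $s$, $p$ and $\theta$ by
\[
\psi(s)=\delta b,\qquad p=p(s),\qquad \theta=\min\Big\{1,\ \frac{db-s}{\Delta}\Big\}.
\]

\begin{theorem}[Proved in Section \ref{sec:final}]\label{thm:main}
Let $d\ge2$ and $b\ge1$. Suppose that $\Delta=(d-1)b$ is at least a sufficiently large absolute constant and at most $(\ln n)^{10}$. Fill an empty table by random-walk insertions, and let $\delta\ge\max\{n^{-1/4},\,(1+\Delta^{-1/4})\delta_0\}$. Then:
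\begin{itemize}
\item the expected number of probes made by the insertion at load factor $1-\delta$ is
\[
\Big(1\pm O\big(\Delta^{-1/2}\log^2\Delta\big)\Big)\cdot\frac1{p\,\theta}\,;
\]
\item with probability $1-O(n^{-8})$, that insertion and all earlier ones succeed.
\end{itemize}
\end{theorem}

The bound is uniform in $n$, so it covers constant $\Delta$ as well as polynomially small $\delta$. Its two factors have simple meanings. The first, $p$, is the fraction of buckets that have room. The second, $\theta$, is the fraction of the stored keys' alternative hashes that have never been tried. Only an untried hash can lead to a bucket with room. The theorem says that the walk meets untried hashes at exactly the rate at which they occur in the table.

The following corollaries are derived in Appendix \ref{app:cor}. In each, $\alpha>0$ is a constant, the hypotheses of Theorem \ref{thm:main} are in force, and $\Delta\to\infty$.

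\begin{corollary}[$d$-ary cuckoo hashing]\label{cor:dary}
If $b=1$, then $\delta_0=e^{-d}$, and the expected number of probes is
\[
(1+o(1))\cdot\frac1\delta\cdot\frac{d}{d-\ln\delta^{-1}} .
\]
\end{corollary}

Thus with $d\ge(1+\alpha)\ln\epsilon^{-1}$, the plain random walk takes $O(\delta^{-1})$ expected time at every load factor $1-\delta\le1-\epsilon$. This is the bound suggested by the experiments of \cite{FPSS}, and it matches bubble-up cuckoo hashing. With $d=\lceil\ln\epsilon^{-1}+\alpha\rceil$, the last insertion takes $\Theta(\epsilon^{-1}\log\epsilon^{-1})$ time. There, bubbling up is faster by a logarithmic factor.

\begin{corollary}[Bucketized cuckoo hashing]\label{cor:bucket}
If $d=2$, then $\delta_0=\Theta(b^{-3/2}(2/e)^b)$. For every $\delta\ge(1+\alpha)\delta_0$, the expected number of probes is $O(\delta^{-1})$. This is tight at $\delta=(1+\alpha)\delta_0$.
\end{corollary}

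\begin{corollary}[Total time]\label{cor:total}
If $s\ge b$, then filling the table to load factor $1-\delta$ takes $(1+o(1))\big(1+(d-1)\ln\theta^{-1}\big)$ expected probes per slot. For $d=2$ and $\delta=(1+\alpha)\delta_0$, this is $(1+o(1))\ln b$.
\end{corollary}

These results concern insertions only, and they are asymptotic in $\Delta$. We have not tried to optimize constants, and the proof gives nothing for small values such as $d=3$, $b=1$.

Section \ref{sec:warmup} is a warmup that accounts for the factor $1/p$. Section \ref{sec:main} accounts for the factor $1/\theta$, which is the main work of the paper.

\section{Related Work}

The loads at which a valid placement exists are known exactly, for $d$-ary cuckoo hashing \cite{DGMMPR,FP,FM}, for two-choice buckets \cite{CSW,FR}, and in general \cite{Lel}. For finding a placement online, Fotakis et al.\ \cite{FPSS} and Dietzfelbinger and Weidling \cite{DW} analyzed breadth-first search. Both obtained expected time $\epsilon^{-O(\log\log\epsilon^{-1})}$ with $db=\Theta(\log\epsilon^{-1})$.

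The analysis of the random walk is the first problem in Mitzenmacher's survey \cite{Mit}. For $b=1$, Frieze, Melsted and Mitzenmacher \cite{FMM} and Fountoulakis, Panagiotou and Steger \cite{FPS} proved bounds polylogarithmic in $n$. Frieze and Johansson \cite{FJ} obtained constant expected time when $d=\Omega(\epsilon^{-1}\log\epsilon^{-1})$, and Walzer \cite{Wal} did so below the peeling threshold. Bell and Frieze \cite{BF} reached the load threshold for every fixed $d\ge3$, with a constant that depends on $d$ and the load in an unspecified way. For $d=2$, Frieze and Petti \cite{FPe} proved constant expected time when $b=\Omega(\epsilon^{-2}\log\epsilon^{-1})$.

Another line of work changes the algorithm. Kuszmaul and Mitzenmacher \cite{KM} obtain $O(\delta^{-1})$ insertions with $b=1$ and $d=\lceil\ln\epsilon^{-1}+\alpha\rceil$. Bell and Kuszmaul \cite{BK} design an insertion algorithm for two-choice buckets with $\operatorname{poly}(\epsilon^{-1})$ expected time. Krapivin and Kuszmaul \cite{KK} also change the hashing scheme, and support all operations in $O(\log\epsilon^{-1})$ worst-case time with high probability.

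Our proof borrows several ideas. Treating first-time probes as coupons is the organizing idea of \cite{KM}. Proving expansion statements for every placement, and regarding the placement as fixed until the walk meets itself, follows \cite{FPS,BF}. Scaling down the edges at high-degree vertices is a known device for sparse random graphs \cite{LLV}. We also use the idea of Kac's return-time formula \cite{Kac}. The new observation is that the already-tried hashes form a nearly doubly stochastic chain, whatever the placement. This lets an argument that is worst-case over placements give an exact constant.

\section{Preliminaries}

\paragraph{General notation.}
We assume the hypotheses of Theorem \ref{thm:main} throughout. Asymptotics are as $\Delta\to\infty$, uniformly in the other parameters. A quantity is \defn{negligible} if it is $\Delta^{-\omega(1)}$. Since $\Delta\le(\ln n)^{10}$, any fixed negative power of $n$ is negligible. Note that $b\le\Delta$, $db\le2\Delta$ and $d^2b\le4\Delta^2$. We fix
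\[
\eta=\frac{\ln\Delta}{\sqrt\Delta},\qquad \ell=\Big\lfloor\frac{\ln n}{10\ln\Delta}\Big\rfloor,\qquad K=\lceil\Delta^{1/3}\ln n\rceil,\qquad\gamma=10^{-7}.
\]
For functions on the buckets, the mean $\bar f$, the inner product $\ip fg$, and the norms $\|f\|=\|f\|_2$ and $\|f\|_4$ refer to the uniform distribution on $[n]$. For a matrix $W$, we write $W(S,S')=\sum_{y\in S,y'\in S'}W(y,y')$.

\paragraph{Cuckoo hashing terminology.}
All hash values are independent and uniform in $[n]$. The load factor is the number of stored keys divided by $bn$. An insertion \defn{fails} if it makes $n$ probes without finishing. Later insertions then make no probes.

A \defn{pair} is a key $x$ together with an index $i$, and its \defn{value} is $h_i(x)$. A pair is \defn{revealed} once it has been probed. A probe is \defn{fresh} if it reveals a pair, and \defn{stale} otherwise. Given the past, the value of a fresh probe is uniform. The \defn{record} is the set of revealed pairs with their values, and $N_y$ is the number of revealed pairs with value $y$.

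Each stored key has one pair \defn{in use}. Its other $d-1$ pairs are \defn{exits} of the bucket where it lives. A full bucket has $\Delta$ exits. When a full bucket is probed, the next probe is a uniformly random one of the exits that it had before the eviction.

A \defn{configuration} is the state of the algorithm just before a probe. An \defn{excursion} is a fresh probe together with the stale probes that immediately follow it. Every insertion starts with a fresh probe, so it is a sequence of excursions.

\paragraph{Background machinery.}
Besides the Chernoff and Bernstein bounds, we need two standard results.

\begin{theorem}[McDiarmid's inequality \cite{McD}]\label{thm:mcd}
If $F$ is a function of $j$ independent random variables, and changing one of them changes $F$ by at most $C$, then $\Pr[|F-\E F|\ge x]\le2\exp(-2x^2/(jC^2))$.
\end{theorem}

\begin{theorem}[Cheeger's inequality \cite{LS}]\label{thm:cheeger}
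Let $W$ be a symmetric nonnegative $n\times n$ matrix with row sums at most $1$, and let $h>0$.
\begin{enumerate}
\item[(a)] If $W$ is stochastic and $W(S,S^c)\ge h|S|$ whenever $|S|\le n/2$, then $\ip g{(I-W)g}\ge\frac{h^2}2\|g\|^2$ whenever $\bar g=0$.
\item[(b)] If $W(S,S)\le(1-h)|S|$ for all $S\subseteq U$, then $\ip g{Wg}\le(1-\frac{h^2}2)\|g\|^2$ whenever $g$ vanishes outside $U$.
\end{enumerate}
\end{theorem}

\section{Warmup: Counting the Fresh Probes}\label{sec:warmup}

The occupancy of the table does not depend on the evictions at all.

\begin{lemma}\label{lem:loads}
In every configuration, bucket $y$ holds $\min\{N_y,b\}$ keys. Every revealed pair that is not in use has a full bucket as its value.
\end{lemma}
\begin{proof}
A pair goes out of use only when its key is evicted. This happens only at a full bucket, and full buckets stay full. So stale probes never change the occupancy of a bucket. A fresh probe adds one key to its bucket unless the bucket is full.
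\end{proof}

The buckets therefore fill as if balls were thrown into them uniformly at random, one per fresh probe. After $\lambda n$ fresh probes, about $\psi(\lambda)n$ slots are free and about $p(\lambda)n$ buckets have room. We will use the elementary relations
\begin{equation}\label{eq:psi}
\psi'(\lambda)=-p(\lambda),\qquad -p(\lambda)\le p'(\lambda)\le0,\qquad p(\lambda)\le\psi(\lambda)\le b\,p(\lambda).
\end{equation}

\begin{lemma}\label{lem:params}
We have $s<db$, $\ n^{-1/4}\le\delta\le p\le\exp\big(-(s-b)_+^2/(4\Delta)\big)$, and
\[
1/\theta\le\min\{2\Delta^{5/4},\ 8\Delta^{1/4}\ln n\}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:psi}, $\delta\le p$ and $|(\ln\psi)'|\le1$. Since $\psi(s)\ge(1+\Delta^{-1/4})\psi(db)$, we get $db-s\ge\frac12\Delta^{-1/4}$, and so $1/\theta\le2\Delta^{5/4}$. The upper bound on $p$ is the Poisson lower-tail bound, using $s\le2\Delta$. Together with $p\ge n^{-1/4}$, it gives $\theta=1-(s-b)_+/\Delta\ge1-\sqrt{(\ln n)/\Delta}$. If $\Delta\ge4\ln n$, then $\theta\ge1/2$. Otherwise $2\Delta^{5/4}\le8\Delta^{1/4}\ln n$.
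\end{proof}

The next proposition is a routine concentration statement, proved in Appendix \ref{app:coupons}.

\begin{proposition}\label{prop:coupons}
With probability $1-O(n^{-10})$, the record in every configuration of the insertion at load factor $1-\delta$ has the following properties.
\begin{enumerate}
\item[(C1)] $|\bar N-s|\le n^{-1/5}$.
\item[(C2)] The fraction $\hat p$ of buckets with $N_y<b$ is $(1\pm n^{-1/6})p$.
\item[(C3)] The sum of $1+N_y/\Delta$ over the buckets with $|N_y-s|>\eta\Delta$ is at most $n\,e^{-(\ln\Delta)^2/20}$.
\end{enumerate}
\end{proposition}

By Lemma \ref{lem:loads} and (C2), each fresh probe ends the insertion with probability about $p$, and no stale probe ever does. So an insertion consists of about $1/p$ excursions on average. It remains to show that an excursion has expected length about $1/\theta$.

\section{The Length of an Excursion}\label{sec:main}

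\subsection{Technical Overview}

The placement of the keys, and the set of hashes that each key has tried, depend on the whole history of the table. We do not try to describe them. Our bounds hold for every configuration whose record satisfies a short list of conditions.

\paragraph{Why the answer is $1/\theta$.}
Freeze the table, and view the revealed exits as a directed graph on the buckets. An excursion is a random walk on this graph that starts at a uniform bucket and stops when it draws an unrevealed exit. By Lemma \ref{lem:loads}, the in-degree of bucket $y$ is essentially $(N_y-b)_+$, regardless of where the keys are. This is nearly the same for almost all $y$. So if we restart the walk at a uniform bucket whenever it stops, we get a chain that is close to doubly stochastic. If its stationary distribution were exactly uniform, it would restart at rate $\theta$, and the mean time between restarts would be $1/\theta$.

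\paragraph{First obstacle: $\theta$ is small.}
The in-degrees vary by a relative $\Delta^{-1/2}$, while an excursion can last more than $\Delta$ steps. So we cannot add up the errors step by step. Instead we show that the chain forgets its past in $O(\log\Delta)$ units of time, so that only these contribute to the error.

\paragraph{Second obstacle: irregular buckets.}
A few buckets have atypical in-degree. For fixed $\Delta$, these in-degrees are unbounded as $n\to\infty$. We first cut such buckets out. To put them back, we must show that they do not lead into traps. The key fact is that the walk quickly leaves \emph{any} set of at most half the buckets. We apply this to the set of buckets from which the expected remaining time is more than twice the average.

\paragraph{Third obstacle: the table is not frozen.}
The real walk differs from the frozen one after it revisits a bucket. Small subgraphs of the hash graph are nearly forests, so revisits occur at a rate of only $O(1/(\ell\Delta))$ per step. Each costs $O(K)$ expected time, and $K\ll\ell\Delta$.

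\subsection{Good Records}

Consider any set of pairs belonging to the first $bn$ keys, such as a record. Let $N_y$ be the number of its pairs with value $y$. Let $J_x(S)$ be the number of its pairs that belong to key $x$ and have a value in $S$.

A \defn{link} from $y$ to $y'$ consists of two distinct pairs of the same key, with values $y$ and $y'$. A \defn{path} of length $k$ is a sequence of $k$ links with distinct keys that passes through distinct buckets $y_0,\dots,y_k$. It is \defn{heavy} if
\[
\sum_{i=1}^k(N_{y_i}-db)_+>\gamma\Delta k .
\]
A \defn{lasso} of length $k$ is a path of length $k-1$, followed by a link of one more key from the last bucket of the path to any bucket of the path. Let $H_k$ be the number of heavy paths of length $k$. Let $\Lambda$ be the number of buckets at which a lasso of length at most $\ell$ starts. Define
\[
Z=1+\frac1n\sum_{k\ge1}e^kH_k+\frac{\Lambda}{\sqrt n}.
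\]

\begin{proposition}\label{prop:graph}
Consider the set of all $dbn$ pairs of the first $bn$ keys, and let $Z_{\rm all}$ be its value of $Z$. Then $\E[Z_{\rm all}]\le3$, and with probability $1-O(n^{-10})$ the set has the following properties.
\begin{enumerate}
\item[(G1)] If $|S|\le n/2$, then at most $0.9\,b|S|$ keys have $J_x(S)>1+0.99(d-1)$.
\item[(G2)] If $|S|\le n^{1/4}$, then $\sum_x(J_x(S)-1)_+\le|S|+30+|S|/\ell$.
\item[(G3)] No heavy path has length $\ln n$ or more.
\end{enumerate}
\end{proposition}

The proof, by first moments, is in Appendix \ref{app:graph}. Properties (G1)--(G3) pass to subsets, and every record has $Z\le Z_{\rm all}$. Call a record \defn{good} if it satisfies (C1)--(C3) and (G1)--(G3). Goodness depends only on revealed values, so conditioning on it does not bias later fresh probes.

\subsection{The Frozen Walk}

Fix a configuration with a good record. For a full bucket $y$, let $R(y,y')$ be the number of revealed exits of $y$ with value $y'$, divided by $\Delta$. For other buckets, let $R(y,y')=0$. Put
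\[
\kappa(y)=1-\sum_{y'}R(y,y'),\qquad \rho(y)=\sum_{y'}R(y',y),
\]
so that $\bar\kappa+\bar\rho=1$.

The \defn{frozen walk} $y_0,y_1,\dots$ moves from $y$ to $y'$ with probability $R(y,y')$, and stops at $y$ with probability $\kappa(y)$. Let $L$ be the number of terms in this sequence, and let $V(y)=\E_y[L]$. Here the subscript $y$ means that $y_0=y$. The subscript $*$ will mean that $y_0$ is uniform. Step $t$ is a \defn{revisit} if $y_t\in\{y_0,\dots,y_{t-1}\}$. Different buckets have different residents, so the walk traces a path before its first revisit, and a lasso at its first revisit.

\begin{lemma}[Expansion]\label{lem:expand}
If $|S|\le n/2$, then $R(S,S)\le0.999|S|$.
\end{lemma}
\begin{proof}
The set $S$ has at most $b|S|$ residents. A resident $x$ supplies at most $J_x(S)-1$ revealed exits with values in $S$. By (G1), the total is at most $(0.99+0.01\cdot0.9)\,b|S|(d-1)$.
\end{proof}

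Call a bucket $y$ \defn{irregular} if $|\rho(y)-\bar\rho|>3\eta$.

\begin{lemma}[Balance]\label{lem:balance}
We have $\bar\kappa=(1\pm O(\eta))\theta$. The sum of $1+\rho(y)$ over the irregular buckets is a negligible fraction of $n$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:loads}, exactly $(N_y-b)_+$ revealed pairs with value $y$ are not in use. The quantity $\Delta\rho(y)$ counts all of them, except those whose key is homeless or lives in a bucket with room. Over all $y$, there are at most $d+\Delta\hat pn$ such exceptions. Call $y$ typical if $|N_y-s|\le\eta\Delta$. By (C3), the sum of $1+\rho(y)$ over atypical buckets is a negligible fraction of $n$.

Suppose first that $s\le b+\eta\Delta$. Typical buckets then have $\rho(y)\le2\eta$, so $\bar\rho\le3\eta$. Hence no typical bucket is irregular, and both $\bar\kappa$ and $\theta$ lie in $[1-3\eta,1]$.

Now suppose that $s>b+\eta\Delta$. By Lemma \ref{lem:params}, $p\le e^{-(\ln\Delta)^2/4}$, so $\hat p$ is negligible by (C2). We may therefore write $\rho(y)=(N_y-b)/\Delta+\zeta(y)$, where $|\zeta|$ has negligible mean. By (C1), $\bar\kappa=1-\bar\rho$ differs negligibly from $1-(s-b)/\Delta=\theta$, and $\theta\ge\Delta^{-2}$. A typical bucket has $\rho(y)\le3$, and it can be irregular only if $|\zeta(y)|>\eta$. By Markov's inequality, this holds for a negligible fraction of the buckets.
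\end{proof}

\begin{lemma}[Revisits]\label{lem:revisit}
\leavevmode
\begin{enumerate}
\item[(a)] For any start and any $k\le n^{1/4}$, a revisit occurs in the first $k$ steps with probability at most $(31+k/\ell)/\Delta$.
\item[(b)] From a uniform start, the first revisit occurs at a step in $(\ell,n^{1/4}]$ with probability at most $32\bar V/(\ell\Delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S=\{y_0,\dots,y_i\}$ be the longest revisit-free initial segment of the walk with at most $k$ buckets. For $t\le i$, let $a_t$ be the number of revealed exits of $y_t$ with values in $\{y_0,\dots,y_t\}$. Given the past, step $t+1$ is a revisit with probability at most $a_t/\Delta$. So the probability in (a) is at most $\E[\sum_ta_t]/\Delta$.

The exits counted by the $a_t$, and the $|S|-1$ exits that the segment used, are distinct exits from $S$ into $S$. By (G2), $\sum_ta_t\le31+|S|/\ell$. This proves (a). For (b), take $k=\lfloor n^{1/4}\rfloor$ and sum only over $t\ge\ell$. That sum is zero unless $|S|>\ell$, so it is always at most $32|S|/\ell\le32L/\ell$.
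\end{proof}

\subsection{Cutting Out the Irregular Buckets}

Let $B$ be the set of buckets $y$ with $R(y,y')>0$ for some irregular $y'$. Every nonzero entry of $R$ is at least $1/\Delta$, so $|B|/n$ is negligible by Lemma \ref{lem:balance}. Let $R'$ be $R$ with the rows in $B$ set to zero. The corresponding \defn{truncated walk} follows the frozen walk, but stops at its first visit to $B$. Define $\kappa'$, $\rho'$, $L'$ and $V'$ for it as before. Let
\[
G=\sum_{k\ge0}(R'^{\mathsf T})^k\one .
\]
Then $\ip Gf$ is the expected sum of $f$ along a truncated walk from a uniform start.

\begin{lemma}\label{lem:regular}
We have $\overline{V'}=(1\pm O(\eta\ln\Delta))/\theta$ and $\|G\|=O(1/\theta)$.
\end{lemma}
\begin{proof}
Consider the stochastic matrix $P(y,y')=R'(y,y')+\kappa'(y)/n$, which restarts the walk whenever it stops. Its column sums are $r=\rho'+\overline{\kappa'}$. We have $0\le\overline{\kappa'}-\bar\kappa=\overline{\rho-\rho'}\le|B|/n$, and $\rho'$ vanishes on irregular buckets. Hence
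\begin{equation}\label{eq:columns}
1-3\eta-\xi(y)\le r(y)\le1+4\eta ,
\end{equation}
where $\xi=\rho-\rho'+\one_{\rm irregular}$ is nonnegative and has negligible mean.

\emph{A spectral gap.} If $|S|\le n/2$, then a restart leaves $S$ with probability at least $1/2$. So Lemma \ref{lem:expand} gives $P(S,S^c)\ge\frac12(|S|-R'(S,S))\ge|S|/2000$. Let $W$ be $(P+P^{\mathsf T})/3$, with its diagonal increased to make it stochastic. By expanding squares,
\[
\ip g{(I-P)g}=\tfrac32\ip g{(I-W)g}-\tfrac12\ip{r-1}{g^2}.
\]
By Theorem \ref{thm:cheeger}(a) and \eqref{eq:columns}, there is an absolute constant $c>0$ such that
\begin{equation}\label{eq:gap}
\ip g{(I-P)g}\ge c\|g\|^2\qquad\text{whenever }\bar g=0 .
\end{equation}

\emph{The stationary density.} Let $u\ge0$ satisfy $P^{\mathsf T}u=u$ and $\bar u=1$, and put $v=u-\one$. Since $\ip u{(I-P)v}=0$ and $|r-1|\le1$,
\[
c\|v\|^2\le\ip v{(I-P)v}=\ip{r-1}v\le\|v\| .
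\]
Hence $\|u\|=O(1)$.

\emph{The restart rate.} We next compute $\nu=\ip u{\kappa'}$. Let $f_t=e^{t(P-I)}\kappa'$ and $g_t=f_t-\bar f_t$. Then $0\le f_t\le1$, and $\ip u{f_t}=\nu$ for every $t\ge0$. By \eqref{eq:gap},
\[
\tfrac{d}{dt}\|g_t\|^2=-2\ip{g_t}{(I-P)g_t}\le-2c\|g_t\|^2 ,
\]
so $\|g_t\|\le e^{-ct}$. Therefore $\nu=\bar f_t\pm O(e^{-ct})$. Also $\frac d{dt}\bar f_t=\ip{r-1}{f_t}$, which by \eqref{eq:columns} lies between $-3\eta\bar f_t-\bar\xi$ and $4\eta\bar f_t$. It follows that
\[
e^{-3\eta t}\,\overline{\kappa'}-t\bar\xi\le\bar f_t\le e^{4\eta t}\,\overline{\kappa'} .
\]
Take $t=(10/c)\ln\Delta$. Since $\overline{\kappa'}=(1\pm O(\eta))\theta$ and $\theta\ge\Delta^{-2}$, we obtain $\nu=(1\pm O(\eta\ln\Delta))\theta$.

\emph{The return time.} Stationarity says that $u=R'^{\mathsf T}u+\nu\one$. Iterating gives $u\ge\nu G$. So $G$ is finite, $R'^k\to0$, and $u=\nu G$. Thus $\overline{V'}=\bar G=1/\nu$ and $\|G\|=\|u\|/\nu$.
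\end{proof}

\subsection{Leaving Small Sets}

We now return to the frozen walk itself. For a set $U$ of buckets, let $\tau_U$ be the number of terms of the walk before it first leaves $U$ or stops. Thus $\tau_U>k$ means that $y_0,\dots,y_k$ all exist and lie in $U$.

\begin{lemma}\label{lem:exit}
Let $|U|\le n/2$ and $k_0=\lceil(2/\gamma)\ln n\rceil$. Then $\Pr_y[\tau_U>k_0]\le0.1$ for every $y$, and $\E_*[\tau_U^4]=O(Z)$.
\end{lemma}
\begin{proof}
Let $A(y,y')=R(y,y')/\max\{1,\rho(y')\}$ for $y,y'\in U$, and let $A$ be zero elsewhere. All row and column sums of $A$ are at most $1$. By Lemma \ref{lem:expand}, we can apply Theorem \ref{thm:cheeger}(b) to $(A+A^{\mathsf T})/2$ with $h=10^{-3}$. This gives $\ip g{Ag}\le(1-5\gamma)\|g\|^2$ for all real $g$.

Applying this to a Perron eigenvector shows that $A$ has spectral radius at most $1-5\gamma$. So $w=\sum_{k\ge0}e^{2\gamma k}A^k\one$ converges, and $(I-e^{2\gamma}A)w=\one$. Taking the inner product with $w$ gives $2\gamma\|w\|^2\le\bar w\le\|w\|$. Hence $\bar w=O(1)$, and so $\ip\one{A^k\one}=O(e^{-2\gamma k})$.

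Next, $\rho(y)\le(N_y-b)_+/\Delta$, so $\max\{1,\rho(y)\}\le\exp((N_y-db)_+/\Delta)$. Along a path of length $k$ in $U$ that is not heavy, the product of the entries of $R$ is therefore at most $e^{\gamma k}$ times the product of the entries of $A$. It follows that
\begin{equation}\label{eq:light}
\Pr\nolimits_*\big[\tau_U>k,\text{ and }y_0,\dots,y_k\text{ form a path that is not heavy}\big]=O(e^{-\gamma k}).
\end{equation}

For a fixed start, \eqref{eq:light} holds with an extra factor of $n$. By (G3), no path of length $k_0$ is heavy. So Lemma \ref{lem:revisit}(a) gives
\[
\Pr\nolimits_y[\tau_U>k_0]\le O(1/n)+O\big((\ln\Delta)/\Delta\big)\le0.1 .
\]

For a uniform start and $1\le k\le\ell$, the first $k$ steps form a heavy path with probability at most $H_k/n\le Ze^{-k}$. They contain a revisit with probability at most $\Lambda/n\le Z/\sqrt n$. Together with \eqref{eq:light}, this gives $\Pr_*[\tau_U>k]=O(Ze^{-\gamma k})$ for $k\le\ell$. After step $\ell$, the remaining time has fourth moment $O(\ln^4n)$, by the first claim and the Markov property. Since $\ell=\Omega(\ln n/\ln\ln n)$, we conclude that
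\[
\E_*[\tau_U^4]=O(Z)+O(Ze^{-\gamma\ell}\ln^4n)=O(Z).\qedhere
\]
\end{proof}

We use Lemma \ref{lem:exit} twice: for a crude bound from every start, and then for a sharp bound on average.

\begin{lemma}\label{lem:worst}
For every $y$, we have $\Pr_y[L\le K]\ge0.8$. In particular, $V(y)\le2K$.
\end{lemma}
\begin{proof}
From a uniform start, the truncated walk visits $B$ with probability $\ip G{\one_B}\le\|G\|\sqrt{|B|/n}$, which is negligible. Call $y$ nice if $V'(y)\le4\overline{V'}$ and the truncated walk from $y$ visits $B$ with probability at most $1/20$. By Markov's inequality, at least half of the buckets are nice, and a nice $y$ has $\Pr_y[L\le80\overline{V'}]\ge0.9$.

By Lemma \ref{lem:exit}, from any start the walk stops or reaches a nice bucket within $k_0$ steps with probability at least $0.9$. By Lemmas \ref{lem:params} and \ref{lem:regular}, $k_0+80\overline{V'}=O(\Delta^{1/4}\ln n)$, which is at most $K$. The bound on $V$ follows from the Markov property.
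\end{proof}

\begin{lemma}\label{lem:frozen}
We have $\bar V=\big(1\pm O(Z^{1/4}\eta\ln\Delta)\big)/\theta$.
\end{lemma}
\begin{proof}
Let $U=\{y:V(y)>2\bar V\}$, so that $|U|\le n/2$, and let $f(y)=\E_y[\tau_U]$. Once the walk is outside $U$, its expected remaining length is at most $2\bar V$. So $V\le f+2\bar V$. By Lemma \ref{lem:exit} and Jensen's inequality, $\|f\|_4=O(Z^{1/4})$.

The frozen and truncated walks differ only after a visit to $B$. With $\beta=|B|/n$, H\"older's inequality gives
\[
0\le\bar V-\overline{V'}\le\ip G{\one_BV}\le\|G\|\big(\beta^{1/4}\|f\|_4+2\beta^{1/2}\bar V\big).
\]
Here $\|G\|=O(\Delta^2)$ and $\beta$ is negligible, so the right side is a negligible multiple of $Z^{1/4}+\bar V$. Since $\bar V$ is finite, we can move the second term to the left and apply Lemma \ref{lem:regular}.
\end{proof}

\subsection{Unfreezing the Walk}

Suppose that the next probe of the real algorithm goes to $y_0$. The rest of its excursion can be coupled with the frozen walk from $y_0$, so that the two agree up to and including the first revisit. Indeed, a bucket that has not yet been visited still has its original residents, and their exits are unchanged.

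\begin{lemma}\label{lem:realworst}
Consider a configuration with a good record in which the next probe is stale. The current excursion makes more than $iK$ further probes with probability at most $2^{-i}$, for every integer $i\ge0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:revisit}(a), the frozen walk makes a revisit in its first $K$ steps with probability $O(\Delta^{-2/3}\ln\Delta)\le0.1$. By Lemma \ref{lem:worst} and the coupling, the real excursion ends within $K$ probes with probability at least $0.7$. Stale probes do not change the record. So if the excursion has not ended, we can repeat the argument in the new configuration.
\end{proof}

\begin{remark}[Handling bad records]\label{rem:revised}
For the analysis only, we use a \defn{revised} insertion that has no limit on its number of probes. It makes no probes if an earlier insertion has failed, or if the record is not good when it starts. Suppose that one of its fresh probes lands in a full bucket and produces a record that is not good. Then it completes that excursion by running the frozen walk of the configuration before the probe, and it stops there. Otherwise it behaves like the real insertion.
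\end{remark}

\begin{proposition}\label{prop:excursion}
Consider a configuration with a good record in which the next probe is fresh. The revised excursion started by that probe has expected length
\[
\big(1\pm O(\sqrt Z\,\eta\ln\Delta)\big)/\theta .
\]
Its length exceeds $1+iK$ with probability at most $2^{-i}$.
\end{proposition}
\begin{proof}
The tail bound follows from Lemmas \ref{lem:worst} and \ref{lem:realworst}. The fresh probe lands in a uniform bucket, so we may couple the excursion with the frozen walk from a uniform start. After the first revisit, each of the two has expected remaining length at most $2K$. Their expected lengths therefore differ by at most $2K\Pr_*[\text{some revisit occurs}]$.

The first revisit occurs by step $\ell$ with probability at most $\min\{1,Z/\sqrt n\}\le\sqrt Z\,n^{-1/4}$. It occurs after step $n^{1/4}$ with probability at most $1/n$, by Lemma \ref{lem:worst}. Lemma \ref{lem:revisit}(b) covers the steps in between. So the expected lengths differ by
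\[
O\big(K\sqrt Z\,n^{-1/4}\big)+O\big(K\bar V/(\ell\Delta)\big)=O(\sqrt Z\,\eta)+O(\eta\bar V).
\]
Lemma \ref{lem:frozen} completes the proof.
\end{proof}

\subsection{Putting the Pieces Together}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $T$ be the number of probes made by the insertion at load factor $1-\delta$. Let $T^*$ be the number made by its revised version, and let $F$ be the number of those that are fresh.

Each of these $F$ probes is made from a good record. By (C2), it finds room with conditional probability $(1\pm n^{-1/6})p$. So $F$ is dominated by a geometric random variable with mean $O(1/p)$. Recall that $1/p\le n^{1/4}$ and that $K$ is polylogarithmic in $n$. By the tail bound in Proposition \ref{prop:excursion},
\[
\Pr[T^*\ge n]\le e^{-n^{\Omega(1)}}\qquad\text{and}\qquad \E[(T^*)^2]=O(K^2/p^2)=O(n).
\]

The hypotheses of the theorem also hold for each of the at most $bn$ earlier insertions. By Propositions \ref{prop:coupons} and \ref{prop:graph} and a union bound, with probability $1-O(n^{-8})$, all of these insertions see only good records and none of them fails. This proves the second claim. On this event $T=T^*$. Since $T\le n$ always, the Cauchy--Schwarz inequality gives $|\E T-\E T^*|=O(n^{-3})$.

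The number of fresh probes of the revised insertion that find room is $0$ or $1$, and it is $1$ with probability $1-O(n^{-8})$. Its expectation also equals $(1\pm n^{-1/6})p\,\E F$. Hence $\E F=(1\pm O(n^{-1/6}))/p$.

Whether the $k$-th excursion takes place is determined before it starts. Summing Proposition \ref{prop:excursion} over $k$, and using $Z\le Z_{\rm all}$, we get
\[
\theta\,\E T^*=\E F\pm O(\eta\ln\Delta)\cdot\E\big[F\sqrt{Z_{\rm all}}\big].
\]
The last expectation is at most $\sqrt{\E[F^2]\,\E[Z_{\rm all}]}=O(1/p)$. Since $\eta\ln\Delta=\Delta^{-1/2}\ln^2\Delta$, the first claim follows.
\end{proof}

\begin{remark}
Often a new key first probes its $d$ buckets in turn, and starts the walk at a random one only if all are full. By symmetry, this amounts to probing them in random order and evicting only at the last. Lemma \ref{lem:loads} is unaffected, and the only change is that up to $d-1$ excursions are cut to length $1$. If $s\le b+\eta\Delta$, then $1/\theta=1+O(\eta)$ anyway. Otherwise $d$ is a negligible fraction of $1/p$. So Theorem \ref{thm:main} also holds for this variant.
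\end{remark}

\section{Conclusion}

We have shown that random-walk insertion makes $(1+o(1))/(p\theta)$ probes in expectation, for any number of choices and any bucket size with $db\to\infty$, at nearly every feasible load. Several questions remain.
\begin{enumerate}
\item What happens under deletions? Lemma \ref{lem:loads} then fails, because a stale probe can find a free slot.
\item What is the exact behavior for small parameters, such as $d=3$ and $b=1$, as the load approaches the threshold?
\item Is there a similar formula for breadth-first search, or for the walk in which every evicted key checks all of its buckets before evicting?
\item Does the formula hold for simple explicit hash functions?
\end{enumerate}

\appendix

\section{Proof of Proposition \ref{prop:coupons}}\label{app:coupons}

Extend the values of the fresh probes to an infinite sequence of independent uniform buckets. For $j\le dbn$, let $N_y(j)$ be the number of times that $y$ occurs among the first $j$ terms. Define
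\[
F_1(j)=\sum_y(b-N_y(j))_+,\qquad F_2(j)=|\{y:N_y(j)<b\}|,
\]
and let $F_3(j)$ be the sum in (C3). Changing one term of the sequence changes each of these by at most $10$. By Theorem \ref{thm:mcd} and a union bound, with probability $1-O(n^{-10})$, all three are within $n^{0.51}$ of their means for every $j\le dbn$. Assume that this holds.

The law of $N_y(j)$ is within total variation distance $j/n^2$ of the Poisson law with mean $j/n$. So $F_1(j)$ and $F_2(j)$ have means within $O(\Delta^2)$ of $n\psi(j/n)$ and $np(j/n)$, respectively.

Consider a configuration of our insertion in which $j$ pairs are revealed, so that $\bar N=j/n$. By Lemma \ref{lem:loads}, $F_1(j)=\delta bn=n\psi(s)$. Hence $|\psi(j/n)-\psi(s)|\le2n^{-0.49}$. The function $\psi$ is decreasing, and by \eqref{eq:psi} we have $|\psi'|\ge p/e\ge n^{-1/4}/e$ within distance $1$ of $s$. Therefore $|j/n-s|\le6n^{-0.24}$, which gives (C1).

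By \eqref{eq:psi} again, $p(j/n)=p\exp(\pm6n^{-0.24})$. Also $|\hat p-p(j/n)|\le2n^{-0.49}\le2n^{-0.24}p$. This gives (C2).

Finally, for any $j$ with $|j/n-s|\le1$, the variable $N_y(j)$ has variance at most $2\Delta$. Bernstein's inequality gives $\Pr[|N_y(j)-s|>\eta\Delta]\le e^{-(\ln\Delta)^2/5}$. By Cauchy--Schwarz, $\E F_3(j)\le4ne^{-(\ln\Delta)^2/10}$. Since $e^{(\ln\Delta)^2}=n^{o(1)}$, the additional $n^{0.51}$ is harmless, and (C3) follows. \qed

\section{Proof of Proposition \ref{prop:graph}}\label{app:graph}

For a nonempty set $S$, write $\sigma=|S|/n$. There are at most $(e/\sigma)^{|S|}$ sets of that size.

\paragraph{Property (G1).}
Fix $S$ with $\sigma\le1/2$, and let $Y$ have distribution $\operatorname{Bin}(d-1,\sigma)$. The relative entropy of $0.99$ with respect to $\sigma$ is at least $0.99\ln\sigma^{-1}-0.057\ge0.9\ln\sigma^{-1}$. So the Chernoff bound gives $\Pr[Y>0.99(d-1)]\le\sigma^{0.9(d-1)}$.

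Call a key $x$ trapped if $J_x(S)>1+0.99(d-1)$, and let $q$ be the probability of this event. A trapped key has $J_x(S)\ge0.99d$, so
\[
0.99\,d\,q\le\E\big[J_x(S)\,\one_{x\text{ trapped}}\big]=d\sigma\Pr[Y>0.99(d-1)]\le d\sigma\cdot\sigma^{0.9(d-1)} .
\]
The number of trapped keys is therefore binomial with mean at most $a/z$, where
\[
a=0.9\,b|S|\qquad\text{and}\qquad z=0.891\,\sigma^{-0.9(d-1)}\ge1.66 .
\]
It exceeds $a$ with probability at most $\exp(-a(\ln z-1+1/z))$. For $z\ge1.66$, we have $\ln z-1+1/z\ge0.2\ln z$. Also $\ln z\ge0.7(d-1)\ln\sigma^{-1}$. So the probability is at most $\sigma^{\Delta|S|/10}$.

Since $e/\sigma\le\sigma^{-3}$ and $\sigma^{|S|}\le1/n$, a union bound over all $S$ gives failure probability at most $n\cdot n^{-(\Delta/10-3)}\le n^{-10}$.

\paragraph{Property (G2).}
Fix $S$ with $|S|\le n^{1/4}$, and put $z=1/(d^2b\sigma)\ge\sqrt n$. For each key,
\[
\E\,z^{(J_x(S)-1)_+}\le1+\sum_{i\ge2}\frac{(d\sigma)^iz^{i-1}}{i!}\le1+\frac\sigma b .
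\]
Let $M=\sum_x(J_x(S)-1)_+$. The keys are independent, so $\E z^M\le e^{|S|}$. For $t\ge0$, Markov's inequality gives
\[
\Pr[M\ge|S|+t]\le(e\,d^2b\,\sigma)^{|S|}\,n^{-t/2}.
\]
Summed over all sets of this size, the bound is at most $(e^2d^2b)^{|S|}n^{-t/2}\le\Delta^{3|S|}n^{-t/2}$. For $t=30+|S|/\ell$, this is at most $n^{-15}$. Now sum over the sizes.

\paragraph{Heavy paths.}
Fix a starting bucket. A path of length $k$ is specified by its keys, its $2k$ indices, and its other $k$ buckets. There are at most $(bn)^kd^{2k}n^k$ choices, and each is present with probability $n^{-2k}$. So the expected number of paths is at most $(d^2b)^k\le(4\Delta^2)^k$.

Condition on a given path being present. If it is heavy, then some $S\subseteq\{y_1,\dots,y_k\}$ has $\sum_{y\in S}N_y>db|S|+\gamma\Delta k$. The path itself contributes at most $2k$ to this sum. The rest is dominated by a binomial variable with mean $db|S|\le2\Delta k$. By Bernstein's inequality and a union bound over $S$, the path is heavy with probability at most $2^ke^{-\gamma^2\Delta k/20}$. For large $\Delta$, it follows that $\E H_k\le ne^{-20k}$. Summing over $k\ge\ln n$ proves (G3).

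\paragraph{The mean of $Z_{\rm all}$.}
By the same count, the expected number of lassos of length $k$ from a given bucket is at most $(d^2b)^k\,k/n$. Since $(d^2b)^\ell\le\Delta^{3\ell}\le n^{0.3}$, we get $\E\Lambda\le\ell^2n^{0.3}\le\sqrt n$. Hence $\E[Z_{\rm all}]\le1+\sum_{k\ge1}e^{-19k}+1\le3$. \qed

\section{Proofs of the Corollaries}\label{app:cor}

\begin{proof}[Proof of Corollary \ref{cor:dary}]
For $b=1$, we have $\psi(\lambda)=p(\lambda)=e^{-\lambda}$. So $\delta_0=e^{-d}$, $s=\ln\delta^{-1}$ and $p=\delta$. Moreover $\theta=\min\{1,(d-s)/(d-1)\}=(1+O(1/d))(d-s)/d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bucket}]
Here $\Delta=b$. For $\lambda\ge1.5b$ and $k<b$, we have $\Pr[X_\lambda=k-1]\le\frac23\Pr[X_\lambda=k]$. Hence
\begin{equation}\label{eq:ratio}
\Pr[X_\lambda=b-1]\le p(\lambda)\le\psi(\lambda)\le3p(\lambda)\le9\Pr[X_\lambda=b-1].
\end{equation}
Stirling's formula at $\lambda=2b$ gives the estimate for $\delta_0$.

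Let $\delta\ge(1+\alpha)\delta_0$. If $s\le1.5b$, then $\theta\ge1/2$ and $p\ge\delta$. If $s>1.5b$, then $p\ge\delta b/3$ by \eqref{eq:ratio}, and $\theta\ge\ln(1+\alpha)/b$ because $|(\ln\psi)'|\le1$. In both cases $1/(p\theta)=O(1/\delta)$.

By \eqref{eq:ratio}, $|(\ln\psi)'|\ge1/3$ on $[1.5b,2b]$. So at $\delta=(1+\alpha)\delta_0$, we have $2b-s=\Theta(1)$ and $\theta=\Theta(1/b)$. Since $p\le\delta b$, it follows that $1/(p\theta)=\Omega(1/\delta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:total}]
Put $\theta(\lambda)=\min\{1,(db-\lambda)/\Delta\}$. The parameter $\lambda$ corresponds to $n(b-\psi(\lambda))$ stored keys, and this quantity has derivative $np(\lambda)$. The function $1/(p(\lambda)\theta(\lambda))$ is increasing, and it is at most $n^{1/3}$ on $[0,s]$. So its sum over the insertions is within $O(n^{1/3})$ of
\[
n\int_0^s\frac{d\lambda}{\theta(\lambda)}=n\big(b+\Delta\ln\theta^{-1}\big).
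\]
Apply Theorem \ref{thm:main} to each insertion, and divide by the number $bn$ of slots. The last claim uses $\theta=\Theta(1/b)$ from the previous proof.
\end{proof}

\end{document}
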